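\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}

\title[Connectivities for knitted and contraction-critical graphs]{Asymptotically optimal connectivity for knitted graphs, and minimal counterexamples to Hadwiger's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{$\ell$-knitted} if, however $\ell$ of its vertices are chosen and partitioned, the parts extend to disjoint connected subgraphs. We prove that every $\ell$-connected graph of minimum degree at least $(3/2+o(1))\ell$ is $\ell$-knitted. In particular, every $(3+o(1))k$-connected graph is $k$-linked. The constants $3/2$ and $3$ are best possible. They replace the constant $8$ of Kawarabayashi and Yu (2026) and the constant $10$ of Thomas and Wollan (2005). We deduce that every minor-minimal $k$-chromatic counterexample to Hadwiger's Conjecture is $(2/3-o(1))k$-connected, where Kawarabayashi and Yu obtained $\lceil k/8\rceil$.
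\end{abstract}

\maketitle

\section{Introduction}

Hadwiger conjectured in 1943 that a graph of chromatic number $k$ must have a $K_k$-minor. The statement is true for $k\le 6$~\cite{RST93}. In 2026, OpenAI~\cite{O26} gave counterexamples of arbitrarily large chromatic number, while Norin and Steiner~\cite{NS26} proved the conjecture up to a constant factor.

A graph is \emph{$k$-contraction-critical} if it is $k$-chromatic and all its proper minors are $(k-1)$-colorable. The non-complete ones are the minor-minimal counterexamples to the conjecture. Mader~\cite{M68} showed that they are $7$-connected when $k\ge7$, and it is conjectured that they are always $k$-connected (see~\cite{LLRY25}). The first linear bound, $\lceil 2k/27\rceil$, is due to Kawarabayashi~\cite{K07}. The best general bound for which we know a proof is the following; it repairs and completes~\cite{KY13,LRY19}.

\begin{theorem}[Kawarabayashi and Yu~\cite{KY26}]\label{KY}
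Every non-complete $k$-contraction-critical graph is $\lceil k/8\rceil$-connected.
\end{theorem}

Lafferty, Liu, Rolek and Yu~\cite{LLRY25} have better bounds for small $k$. They regard even $k/2$ as out of reach of the existing proofs.

The linear bounds come from theorems on disjoint paths. A graph is \emph{$k$-linked} if any $k$ disjoint pairs of vertices can be joined by disjoint paths. Bollob\'as and Thomason~\cite{BT96} showed that connectivity $22k$ suffices for this, and Thomas and Wollan~\cite{TW05} lowered it to $10k$. We use a more general property, which goes back to~\cite{BT96,KY13}.

\begin{definition}
Let $S\subseteq V(G)$. The pair $(G,S)$ is \emph{knitted} if each partition $S_1,\dots,S_t$ of $S$ admits disjoint connected subgraphs $C_1,\dots,C_t$ of $G$ with $S_i\subseteq V(C_i)$. If this holds for all $S$ of size $\ell$, then $G$ is \emph{$\ell$-knitted}.
\end{definition}

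\begin{definition}
A \emph{separation of $(G,S)$} is a pair $(A,B)$ with $A\cup B=V(G)$ and $S\subseteq A\ne V(G)$, such that no edge joins $A\setminus B$ to $B\setminus A$. Its \emph{order} is $|A\cap B|$.
\end{definition}

Kawarabayashi and Yu~\cite{KY26} prove that $8\ell$-connected graphs are $\ell$-knitted. Postle and Wood~\cite[Section 4]{PW26} refine their method: in an $\ell$-connected graph, minimum degree $6\ell+4a+6s+20$ suffices for partitions with at most $a$ non-singleton parts, each of size at most $s$. Our structural theorem determines the correct leading constant.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $c_\varepsilon$ with the following property. Let $S\subsetneq V(G)$ and $|S|=\ell$. Suppose that every separation of $(G,S)$ has order at least $\ell$, and that all vertices outside $S$ have degree at least $(3/2+\varepsilon)\ell+c_\varepsilon$. Then $(G,S)$ is knitted.
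\end{theorem}

\begin{corollary}
Every $\ell$-connected graph of minimum degree at least $(3/2+o(1))\ell$ is $\ell$-knitted. Every $2k$-connected graph of minimum degree at least $(3+o(1))k$ is $k$-linked.
\end{corollary}

Neither constant can be lowered, by a well-known example (see~\cite{FKMPW14}). Delete $k$ disjoint edges from $K_{3k-1}$. The resulting graph is $(3k-3)$-connected, but only $k-1$ vertices are available to join the $k$ non-adjacent pairs.

The improvement of Theorem~\ref{KY} now follows by the argument of~\cite{KY13,KY26}.

\begin{theorem}\label{critical}
For every $\varepsilon>0$ and all sufficiently large $k$, every non-complete $k$-contraction-critical graph has connectivity at least $(2/3-\varepsilon)k$.
\end{theorem}

\begin{proof}
Let $S$ be a minimum cutset of such a graph $G$, and suppose that $\ell=|S|<(2/3-\varepsilon)k$. Write $G=G_1\cup G_2$, where $G_1\cap G_2=G[S]$ and each $G_i$ has a vertex outside $S$. A separation of $(G_i,S)$ of order less than $\ell$ would give a smaller cutset. All degrees in $G$ are at least $k-1$, which exceeds $(3/2+\varepsilon)\ell+c_\varepsilon$ for large $k$. So both pairs $(G_i,S)$ are knitted by Theorem~\ref{main}.

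Let $S_1,\dots,S_t$ be the classes of an optimal coloring of $G[S]$. Any two of them are joined by an edge. Extend them to disjoint connected subgraphs of $G_1$, contract these, and delete the rest of $G_1$. This proper minor of $G$ is $(k-1)$-colorable. Hence $G_2$ has a $(k-1)$-coloring in which $S_j$ has color $j$ for each $j$. By symmetry so does $G_1$, and the two combine to a $(k-1)$-coloring of $G$, a contradiction.
\end{proof}

We do not reach the conjectured connectivity $k$. By the example above, $2/3$ is the limit of any argument that derives knittedness from degrees and connectivity alone. We also do not estimate $c_\varepsilon$, so we claim nothing new for small $k$.

The rest of the paper proves Theorem~\ref{main}. The proofs in~\cite{TW05,KY26} contract edges until a dense neighborhood appears. We instead solve a fractional problem and round it. Section~\ref{frames} moves $S$ to a part of the graph, called a frame, in which flows can be spread thinly over the edges. Section~\ref{small} treats frames with $O(\ell)$ vertices; this is where the constant $3/2$ arises. Sections~\ref{boundary} and~\ref{large} reduce the general case to that one.

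\section{Frames in highly connected pairs}\label{frames}

Fix $0<\gamma\le10^{-3}$ and put $\theta=1-\gamma$. From now on $\ell=|S|$ is large in terms of all constants, and $(G,S)$ has no separation of order less than $\ell$. We let $D=\delta\ell$ for a constant $0<\delta\le\gamma$. A set is \emph{big} if it has at least $\ell/10$ vertices. We write $d(z,X)$ for the number of neighbors of $z$ in $X$, $e(X,X')$ for the number of edges between disjoint sets $X,X'$, and $f(X)=\sum_{x\in X}f(x)$.

We measure boundaries so that a vertex costs $1$ and an edge costs $1/D$.

\begin{definition}
For $X\subseteq Y\subseteq V(G)$, let
\[
b_X(z)=\min\{1,d(z,X)/D\},\qquad c_Y(X)=\sum_{z\in Y\setminus X}b_X(z).
\]
When $Y$ is understood we write $c(X)$, and we put $\overline X=X\cup\{z\in Y:d(z,X)\ge D\}$ and $X^*=Y\setminus\overline X$.
\end{definition}

The function $c$ is subadditive, and
\begin{equation}\label{mixed}
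c(X)=|\overline X\setminus X|+\frac{e(X,X^*)}D=\min_{N\subseteq Y\setminus X}\Big(|N|+\frac{e(X,Y\setminus(X\cup N))}D\Big).
\end{equation}
In particular $c(X^*)\le c(X)$. We need the following form of the usual uncrossing inequality.

\begin{lemma}\label{private}
Let $X_i\subseteq Y$ for $i\in I$, and let $P_i=X_i\setminus\bigcup_{j\ne i}\overline{X_j}$. Then $\sum_ic(P_i)\le\sum_ic(X_i)$.
\end{lemma}

\begin{proof}
Bound $c(P_i)$ by~\eqref{mixed}, using the set $N_i=\overline{X_i}\setminus(P_i\cup\bigcup_{j\ne i}X_j)$. A vertex outside $\bigcup_jX_j$ is in $N_i$ only if it is in $\overline{X_i}\setminus X_i$. A vertex of $X_j$ can be in $N_i$ only for $i=j$, and then it lies in some $\overline{X_k}\setminus X_k$. Thus $\sum|N_i|\le\sum|\overline{X_i}\setminus X_i|$.

Now take an edge $wz$ with $w\in P_i$ and $z\in Y\setminus(P_i\cup N_i)$. If $z\in X_i^*$, charge it to $e(X_i,X_i^*)$. Otherwise $z\in X_j$ for some $j\neq i$, and we charge it to $e(X_j,X_j^*)$. The edge is counted twice only if $z$ lies in some $P_j$, and then the two charges go to $i$ and to $j$.
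\end{proof}

A \emph{fractional linkage} assigns non-negative weights to paths that start in $S$ (one-vertex paths are allowed), so that each vertex lies on paths of total weight at most $1$. It \emph{delivers} to $x$ the total weight of the paths ending at $x$. It \emph{stops at $Y$} if its paths meet $Y$ only in their last vertices. Let $r_Y(A)$ be the least size of a set meeting all paths from $S$ to $A$ of this kind. Then $r_Y$ is the rank function of a matroid (a gammoid), whose bases are the sets of ends of $\ell$ disjoint such paths. A function $g\ge0$ is delivered by a fractional linkage that stops at $Y$ if and only if $g(A)\le r_Y(A)$ for all $A$. For these standard facts see~\cite{S03}.

\begin{definition}
Let $Y,T$ be disjoint vertex sets with $Y\ne\emptyset$ and $Y\cap S=\emptyset$. The pair $(Y,T)$ is a \emph{$d$-region} if $d(y,Y\cup T)\ge d$ for all $y\in Y$, and some fractional linkage in $G-Y$ delivers $\theta$ to every vertex of $T$. A triple $(Y,T,f)$ with $f:Y\cup T\to[0,\theta]$ is a \emph{frame} if
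\begin{enumerate}
\item[(i)] $f(Y\cup T)=\ell$, and $f$ is delivered by a fractional linkage that stops at $Y$;
\item[(ii)] $f(z)=\theta$ and $d(z,Y)\ge D$ for all $z\in T$.
\end{enumerate}
\end{definition}

In both cases $|T|\le\ell/\theta<1.01\ell$. In a frame, $N(v)$ denotes the set of neighbors of $v$ in $Y\cup T$, and for $X\subseteq Y$ we put
\[
\beta(X)=f(X)+\theta\sum_{z\in(Y\cup T)\setminus X}b_X(z).
\]
Thus $\beta(Y)=\ell$ and $\theta c(X)\le\beta(X)\le\ell+\theta c(X)$.

For $\theta\le\lambda\le1$, consider the following network on $Y\cup T$. A source has an arc of capacity $f(x)$ to each vertex $x$. Each vertex has capacity $\lambda$. For $y\in Y$ and $z\in N(y)$, there is an arc of capacity $\lambda/D$ from $z$ to $y$. A \emph{$\lambda$-flow to $U\subseteq Y\cup T$} is a flow of value $\ell$ from the source to $U$. We view it as a weighted family of paths of $G$, each having only its last vertex in $U$. The paths starting at $x$ have total weight $f(x)$.

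\begin{lemma}\label{flow}
If there is no $\lambda$-flow to $U$, then some $X\subseteq Y$ satisfies
\[
\beta(X)+(\lambda-\theta)c(X)<\ell\quad\text{and}\quad|U\setminus X|<\ell/\theta .
\]
\end{lemma}

\begin{proof}
Split each vertex into an entry and an exit, and take a cut of capacity less than $\ell$. Let $X$ consist of the vertices of $Y$ whose entries are on the sink side. The cut pays $f(X)$ for arcs from the source. It also pays at least $\lambda b_X(z)$ at each $z\in Y\setminus X$, and at least $\theta b_X(z)$ at each $z\in T$. The payment at each $z\in U\setminus X$ is at least $\theta$.
\end{proof}

The next theorem is proved by choosing a minimal set with small boundary, in the spirit of Mader~\cite{M72}. The point is to require that the whole boundary can be supplied from $S$.

\begin{theorem}\label{frame}
Let $(Y_0,T_0)$ be a $d$-region with $d\ge3\ell/2$. Then there is a frame $(Y,T,f)$ with $Y\subseteq Y_0$ such that $|N(y)|\ge d-D$ for all $y\in Y$, and $\beta(X)\ge\ell$ for every big $X\subseteq Y$.
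\end{theorem}

\begin{proof}
Put $V_0=Y_0\cup T_0$. Call a big set $X\subseteq Y_0$ \emph{admissible} if some fractional linkage in $G-X$ delivers at least $\theta b_X(z)$ to each $z\in V_0\setminus X$. The set $Y_0$ is admissible. Let $Y$ be a minimal admissible set, let $T=\{z\in V_0\setminus Y:d(z,Y)\ge D\}$, and let $L=V_0\setminus(Y\cup T)$. We have
\[
|T|+e(Y,L)/D\le\ell/\theta\quad\text{and}\quad d|Y|\le|Y|(|Y|+|T|)+e(Y,L).
\]
As $Y$ is big, these give $|Y|>0.4\ell$. So $Y-y$ is big for all $y\in Y$.

Start with the function that equals $\theta b_Y$ on $V_0\setminus Y$ and $0$ elsewhere. Raise its values on $Y$ as far as the constraints $r_Y$ allow, and call the result $g$. Fix a fractional linkage that stops at $Y$ and delivers $g$. The paths ending at $z\in L$ have just enough weight to send $\theta/D$ along each edge from $z$ to $Y$. Accordingly, put
\[
f(y)=g(y)+\theta d(y,L)/D\quad(y\in Y),\qquad f(z)=\theta\quad(z\in T).
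\]
Suppose that $f(y)\ge\theta$ for some $y\in Y$. Extend paths along the edges from $L$ to $y$, using at most $\theta/D$ on each, until $y$ receives at least $\theta$. Discard the paths ending in $Y-y$. This shows that $Y-y$ is admissible, a contradiction. So $f(y)<\theta$ for all $y\in Y$. In particular $d(y,L)<D$, which gives the degree bound.

Next we show that $g$ has total $\ell$. Each $y\in Y$ lies in a set $A$ with $g(A)=r_Y(A)$, and such sets are closed under union. So one of them, say $A$, contains $Y$. Let $Q$ be a set of $r_Y(A)$ vertices as in the definition of $r_Y(A)$. Every vertex of $Q$ lies on paths of total weight $1$, whereas $y\in Y$ lies on weight $g(y)<1$. Thus $Q$ is disjoint from $Y$ and separates it from $S$, whence $g(A)=|Q|\ge\ell$. Extending paths along all edges from $L$ to $Y$, we see that $(Y,T,f)$ is a frame.

Finally let $X\subseteq Y$ be big. In the network with $\lambda=\theta$, merge $X$ into a sink of unlimited capacity. The minimum cut has capacity $\min\{\beta(X_1):X\subseteq X_1\subseteq Y\}$. Take a minimizing $X_1$. A maximum flow saturates the corresponding cut, and each of its paths crosses that cut once. So its paths that start outside $X_1$, stopped just before they enter $X_1$, bring $\theta b_{X_1}(z)$ to each $z\in(Y\cup T)\setminus X_1$. Append them to the fractional linkage, but do not extend paths along the edges from $L$ to $X_1$. Each $z\in L$ then keeps $\theta b_{X_1}(z)$. Hence $X_1$ is admissible, so $X_1=Y$ and $\beta(X)\ge\beta(Y)=\ell$.
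\end{proof}

\begin{lemma}\label{restrict}
Let $(Y,T,f)$ be a frame with $|N(y)|\ge d$ for all $y\in Y$. If $X\subseteq Y$ is big and $c(X)\le D$, then there is a $(d-3D)$-region $(Y_0,T)$ with $Y_0\subseteq X$.
\end{lemma}

\begin{proof}
We have $|\overline X\setminus X|\le D$ and $e(X,X^*)\le D^2$. Obtain $Y_0$ from $X$ by deleting the at most $D$ vertices with more than $D$ neighbors in $X^*$. Each remaining vertex loses at most $3D$ neighbors. The paths that deliver $\theta$ to the vertices of $T$ avoid $Y$.
\end{proof}

\section{Small frames yield knitted pairs}\label{small}

The following two properties of a frame allow us to knit.

\begin{definition}
A frame $(Y,T,f)$ is \emph{cohesive} if $d(x,Y)\ge D$ for all $x\in Y\cup T$, and $e(X,Y\setminus X)\ge D^2/8$ whenever $X\subseteq Y$ and $|X|,|Y\setminus X|\ge D/2$. It is \emph{balanced} if there are a probability distribution $\mu$ on $Y$ and, for each $v$ in its support, a $1$-flow $F_v$ to $N(v)$, such that
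\begin{equation}\label{balance}
\sum_v\mu(v)\lambda_v(y)+\frac\ell2\,\mu(y)\le1-\frac\gamma4\qquad\text{for all }y\in Y.
\end{equation}
Here $\lambda_v(y)$ is the total weight of the paths of $F_v$ containing $y$.
\end{definition}

Informally, each of the at most $\ell/2$ non-singleton parts picks a center $v$ according to $\mu$ and travels to it along $F_v$. The left side of~\eqref{balance} bounds the expected use of $y$. We round this fractional solution with two known results.

\begin{theorem}[Chekuri, Vondr\'ak and Zenklusen {\cite[Corollary 1.2]{CVZ09}}]\label{CVZ}
Let $f$ lie in the base polytope of a matroid on $n$ elements. There is a random base $Z$ with $\Pr(x\in Z)=f(x)$ such that, for all $a_x\in[0,1]$ and $0\le t\le n$,
\[
\Pr\Big(\Big|\sum_{x\in Z}a_x-\sum_xa_xf(x)\Big|\ge t\Big)\le2e^{-t^2/(3n)}.
\]
\end{theorem}

\begin{theorem}[Kahn {\cite[Theorem 1.2]{Ka96}}]\label{Kahn}
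For all $r$ and $\xi>0$ there is $\sigma>0$ with the following property. Suppose that a hypergraph with edges of size at most $r$ has a fractional matching of total weight $w$, in which the edges through any two distinct vertices have total weight less than $\sigma$. Then it has a matching of size at least $(1-\xi)w$.
\end{theorem}

The few connections lost in rounding are made through a random reservoir, as in~\cite{RRS06}.

\begin{theorem}\label{round}
Let $C$ be a constant. If there is a cohesive balanced frame $(Y,T,f)$ with $n=|Y\cup T|\le C\ell$, then $(G,S)$ is knitted.
\end{theorem}

\begin{proof}
Implicit constants depend only on $\gamma,\delta,C$. Apply Theorem~\ref{CVZ} to $f$ and the restriction of the matroid $r_Y$ to $Y\cup T$. There are $\ell$ disjoint paths from $S$ to the random base $Z$ that avoid $Y\setminus Z$. So it suffices to show that $(G[Y\cup Z],Z)$ is knitted for some outcome $Z$.

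Put $\kappa=\gamma/4$. Place each vertex of $Y\setminus Z$ independently in a set $R$ with probability $\kappa$, and in a set $B$ otherwise. For a small constant $\xi>0$ chosen below, define
\[
r_0(x)=\frac{\mathbf 1_{x\in Z}}{f(x)},\qquad r_1(y)=\frac{\mathbf 1_{y\in B}}{(1-\kappa)(1-f(y))},\qquad r_2(y)=\frac{\mathbf 1_{y\in R}}{\kappa(1-f(y))},
\]
where $f(x)\ge\xi$ and $y\in Y$. These variables are bounded and have mean $1$. Suppose that polynomially many vectors $(a_x)$ with $0\le a_x=O(1/\ell)$ are fixed in advance. By Theorem~\ref{CVZ} and Hoeffding's inequality, with high probability all of them satisfy
\begin{equation}\label{conc}
\sum_xa_xr_i(x)=\sum_xa_x+O(\ell^{-1/3})\qquad(i=0,1,2),
\end{equation}
where the sums run over the domain of $r_i$. We use~\eqref{conc} for $O(\ell^2)$ vectors, none depending on $Z$ or $R$. Fix an outcome for which it holds for all of them.

\begin{claim}\label{reservoir}
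There is a constant $\xi_0>0$, independent of $\xi$, such that any list of at most $\xi_0\ell$ pairs from $Z$ can be joined by paths whose interiors are disjoint and lie in $R$.
\end{claim}

\begin{proof}
Let $\ell^jw_j(x,y)$ be the number of walks from $x$ to $y$ with $j$ interior vertices, all in $Y$. Fix $x$ and start with $X=N(x)\cap Y$. As long as $|Y\setminus X|\ge D/2$, cohesion gives at least $D^2/(16n)$ vertices of $Y\setminus X$ with at least $D^2/(16n)$ neighbors in $X$; add them to $X$. After $O(1)$ rounds, every vertex of the frame has at least $D/2$ neighbors in $X$. By induction over the rounds, each $y\in Y\cup T$ has $w_j(x,y)=\Omega(1)$ for some $1\le j=O(1)$.

Define $w'_j$ in the same way, but weight each walk by the product of $r_2$ over its interior vertices. Then
\[
w'_j(x,y)=\ell^{-1}\sum_{z\in N(y)\cap Y}r_2(z)w'_{j-1}(x,z),
\]
so~\eqref{conc} gives $w_j'=w_j+o(1)$ by induction. Hence $\Omega(\ell^j)$ of the walks have their interiors in $R$. A given vertex is interior to only $O(\ell^{j-1})$ of them, so the paths can be chosen greedily.
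\end{proof}

Put $s=\lceil10/\xi_0\rceil$ and $\xi=\xi_0/(20sC)$. For $v$ in the support of $\mu$, we turn $F_v$ into a random walk. Let $g_0(x,y)$ be the weight of its paths whose first step is from $x$ to $y$, and let $g_1(x,y)$ be the weight of those that take this step later. Put $t_v(y)=\lambda_v(y)-f(y)$. Start mass $f(x)$ at each vertex $x$. The walk stops on reaching $N(v)$. Until then it moves from $x$ to $y$ with probability $g_0(x,y)/f(x)$ at the first step, and $g_1(x,y)/t_v(x)$ at later steps. By flow conservation and induction on the number of steps, the total mass that ever arrives at $y$ is at most $t_v(y)$.

Discard the walks that start at a vertex with $f<\xi$, or step to a vertex with $t_v<\xi$, or take more than $1/\xi$ steps. This loses mass at most $3\xi n$. All steps of the remaining walks have probability at most $1/(\xi D)=O(1/\ell)$. If $P=x_0\dots x_j$ is a remaining walk and $\pi(P)$ is its mass, put
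\[
\pi_v(P)=\pi(P)\,r_0(x_0)\,r_1(x_1)\cdots r_1(x_j).
\]
This is $O(\ell^{-j})$, and it vanishes unless $x_0\in Z$ and $x_1,\dots,x_j\in B$.

\begin{claim}\label{walks}
With respect to $\pi_v$, the walks from any $z\in Z$ have weight at most $1+o(1)$, and the walks through any $y\in B$ have weight at most $r_1(y)t_v(y)+o(1)$. The total weight is at least $\ell-3\xi n-o(\ell)$.
\end{claim}

\begin{proof}
By~\eqref{conc}, the probabilities of the retained steps from a vertex, each multiplied by $r_1$ of its head, sum to at most $1+o(1)$. So the completions of an initial segment weigh at most $1+o(1)$ times as much as the segment. Since $f(z)r_0(z)=1$, the first assertion follows.

For $1\le i\le1/\xi$, let $q_i(y)$ be the mass of the initial segments with $i$ steps that end at $y$ and have not yet been discarded. Let $q_i'(y)$ be their reweighted mass. Induction on $i$, using~\eqref{conc}, gives $q'_i(y)=r_1(y)(q_i(y)+o(1))$. As $\sum_iq_i(y)\le t_v(y)$, this yields the second assertion. For the third, sum over $i$ and over $y\in N(v)\cap Y$, add the one-vertex walks, and apply~\eqref{conc} once more.
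\end{proof}

Now fix a partition of $Z$. Regard each part of size between $2$ and $2s$ as a \emph{block}, and split each larger part into blocks of size between $s$ and $2s$. There are $m\le\ell/2$ blocks. Form a hypergraph whose vertices are the blocks and the elements of $B$. For each block $J$, center $v\in B$ and choice of a walk $P_z$ from each $z\in J$, give weight
\[
\mu(v)r_1(v)\prod_{z\in J}\pi_v(P_z)\quad\text{to the edge}\quad\{J,v\}\cup\bigcup_{z\in J}\big(V(P_z)-z\big).
\]
We keep only the edges of positive weight. They have bounded size, and each gives a connected subgraph containing its block.

By Claim~\ref{walks} and~\eqref{conc}, the weight at a block is at most $1+o(1)$. By~\eqref{balance}, the weight at $y\in B$ is at most
\[
r_1(y)\Big(m\mu(y)+\sum_v\mu(v)t_v(y)\Big)+o(1)\le\frac{1-\kappa-f(y)}{(1-\kappa)(1-f(y))}+o(1)\le1+o(1).
\]
Here~\eqref{conc} applies because $\mu\le2/\ell$. The total weight is at least $m-3\xi n-o(\ell)$, since $\prod a_z\ge1-\sum(1-a_z)$ for $a_z\in[0,1]$.

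Fix $J$ and the lengths of the walks. Each choice is then a sequence of some number $p$ of vertices of $B$, and it has weight $O(\ell^{-p})$. Only $O(\ell^{p-1})$ sequences contain one given vertex, and only $O(\ell^{p-2})$ contain two. So the edges through any two vertices of the hypergraph have weight $O(1/\ell)$.

After scaling by $1-o(1)$, Theorem~\ref{Kahn} gives a matching that covers all but $4\xi C\ell$ blocks. To connect the uncovered blocks, and to join blocks from the same part, we need at most $8s\xi C\ell+\ell/s\le\xi_0\ell$ further paths. Claim~\ref{reservoir} supplies them.
\end{proof}

\begin{theorem}\label{bounded}
Let $C\ge1$ be a constant. If there is a $(3/2+3\gamma)\ell$-region $(Y_0,T_0)$ with $|Y_0|\le C\ell$, then $(G,S)$ is knitted.
\end{theorem}

\begin{proof}
The hypothesis does not involve $D$, so we may take $\delta=\gamma/(4j+1)$, where $j=\lceil\log_2(10C)\rceil$. Take a frame $(Y,T,f)$ from Theorem~\ref{frame}. If $Y$ splits into two big sets with at most $D^2$ edges between them, apply Lemma~\ref{restrict} to the smaller set and repeat. This happens at most $j$ times. So the final frame has no such split, and $|N(y)|\ge(3/2+2\gamma)\ell$ for all $y\in Y$. If $X\subseteq Y$ is not big, each of its vertices has at least $\ell/3$ neighbors in $Y\setminus X$. Hence the frame is cohesive.

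Let $v\in Y$. Every $X\subseteq Y$ with $|N(v)\setminus X|<\ell/\theta$ is big, and so has $\beta(X)\ge\ell$. By Lemma~\ref{flow} there is a $\theta$-flow $F_v$ to $N(v)$. Each of its paths has exactly one vertex in $N(v)$, and $\lambda_v=\theta$ on $T$. Therefore
\[
\sum_{y\in Y}\big(\theta-\lambda_v(y)\big)\ge\theta|N(v)|-\ell\ge\frac\ell2 .
\]
So there is a stochastic matrix $p$ on $Y$ with $\frac\ell2p(v,y)\le\theta-\lambda_v(y)$ for all $v,y$. Let $\mu$ be a stationary distribution of $p$. Averaging over $v$ gives $\frac\ell2\mu(y)\le\theta-\sum_v\mu(v)\lambda_v(y)$. Thus the frame is balanced, and Theorem~\ref{round} applies.
\end{proof}

Call a minor \emph{dense} if it has at most $24\ell$ vertices and minimum degree at least $3\ell$. The induction in the next proof is that of Robertson and Seymour~\cite{RS95} and of Bollob\'as and Thomason~\cite{BT96}.

\begin{lemma}\label{minor}
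If $G-S$ has a dense minor, then $(G,S)$ is knitted.
\end{lemma}

\begin{proof}
We drop the standing assumption on separations, and prove the following by induction on $|V(G)|$. Let $B_1,\dots,B_k$ be at most $24\ell$ disjoint non-empty sets, at least one of which avoids $S$. Suppose that
\begin{enumerate}
\item[(a)] each $B_i$ that avoids $S$ is connected and adjacent to at least $3\ell$ of the other sets;
\item[(b)] if $B_i$ meets $S$, then so does every component of $G[B_i]$;
\item[(c)] every separation $(A,B)$ of $(G,S)$ with some $B_i\subseteq B\setminus A$ has order at least $\ell$.
\end{enumerate}
Then $(G,S)$ is knitted.

Suppose first that a separation as in (c) has order $\ell$ and $A\ne S$. By (c) and Menger's Theorem, $G[A]$ has $\ell$ disjoint paths from $S$ to $S'=A\cap B$. A component of $G[B_i\cap B]$ that avoids $S'$ is a component of $G[B_i]$ that avoids $S$, so it is all of $B_i$. Hence the non-empty sets $B_i\cap B$ satisfy (a) and (b) for $(G[B],S')$. They satisfy (c), since a separation $(A',B')$ of that pair gives the separation $(A\cup A',B')$ of $(G,S)$. So $(G[B],S')$ is knitted by induction, and then so is $(G,S)$.

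If there is no such separation, then (c) survives the deletion of a vertex outside $S\cup\bigcup B_i$. It also survives the contraction of an edge within some $B_i$ that has an end outside $S$. So we may assume that neither operation is available. Then each vertex outside $S$ is by itself one of the sets $B_i$. Thus $(G,S)$ has no separation of order less than $\ell$, and $(V(G)\setminus S,S)$ is a $3\ell$-region. Apply Theorem~\ref{bounded} with $C=24$.
\end{proof}

\section{A theorem on sets with small boundary}\label{boundary}

From now on $D=\gamma\ell$. In this section we find a set of $O(\ell)$ vertices that is much larger than its boundary. Passing to a weak expander and growing branch sets in it greedily are familiar devices; see~\cite{KS96,PRS94}. We also use a separator theorem.

\begin{theorem}[Alon, Seymour and Thomas~\cite{AST90}]\label{AST}
In an $n$-vertex graph with no $K_h$-minor, one can delete at most $h^{3/2}n^{1/2}$ vertices so that the rest splits into two sets of size at most $2n/3$ with no edge between them.
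\end{theorem}

\begin{theorem}\label{amenable}
For every $K\ge1$ there is a constant $C$ with the following property. If $Y\ne\emptyset$ and $G[Y]$ has no dense minor, then some non-empty $X\subseteq Y$ satisfies $|X|\le C\ell$ and $c_Y(X)\le|X|/K$.
\end{theorem}

\begin{proof}
We take $C$ large. Implicit constants depend only on $\gamma$.

\begin{claim}\label{sparsecut}
Let $A\subseteq Y$ have size $n=t\ell$ with $t\ge C$, and put $\phi=t^{-1/10}$. Then some $X\subseteq A$ satisfies $|X|\le n/2$ and $c_A(X)<\phi|X|$.
\end{claim}

\begin{proof}
Suppose not. If $t>\ell^3$, then Theorem~\ref{AST} with $h=3\ell+1$ gives a set $X$ with $n/4\le|X|\le n/2$ and $c_A(X)\le6\ell^2\sqrt t<\phi n/4$. So $t\le\ell^3$.

We first show that for each $F\subseteq A$ with $|F|\le\phi^2n/30$ there is $U=U(F)\subseteq A\setminus F$ such that
\begin{equation}\label{expander}
|A\setminus U|\le3|F|/\phi,\qquad c_U(X)\ge\phi|X|/2\quad\text{for }X\subseteq U,\ |X|\le n/2.
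\end{equation}
Choose $X_0\subseteq A\setminus F$ maximal with $|X_0|\le n/2$ and $c_{A\setminus F}(X_0)\le\phi|X_0|/2$. Then $\phi|X_0|\le|F|+\phi|X_0|/2$, so $U=A\setminus(F\cup X_0)$ satisfies $|A\setminus U|\le3|F|/\phi\le\phi n/10$. The second inequality in~\eqref{expander} follows from this bound when $|X|\ge n/4$, and from the maximality of $X_0$ otherwise.

By~\eqref{expander}, $G[U]$ has minimum degree at least $\phi D/2$. Its balls grow by a factor $1+\phi/2$ until they have more than $n/2$ vertices. So its diameter is $O(\phi^{-1}\log t)$.

Put $k=12\ell$, $s=\lceil\ell\sqrt t\,\rceil$ and $m=60ks/(\phi^2n)$. Note that $m\ge1$, as $t\le\ell^3$. We construct disjoint connected sets $A_1,\dots,A_k,B_1,\dots,B_k$ in this order, each of size $O(t^{0.6}\log t)$. Together they have $O(nt^{-0.4}\log t)\le\phi^3n/1500$ vertices. Each $A_i$ comes with a set $N_i$ of $s$ vertices, all of which are in $A_i$ or adjacent to it.

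To construct $A_i$, let $F$ consist of $A_1\cup\dots\cup A_{i-1}$ and the vertices lying in at least $m$ of $N_1,\dots,N_{i-1}$. There are at most $ks/m=\phi^2n/60$ of the latter. Start with one vertex of $U=U(F)$, and let $X$ denote the closed neighborhood of $A_i$ in $U$. While $|X|<s$, some vertex of $X$ has at least $\phi D/2$ neighbors in $U\setminus X$, by~\eqref{expander}; add it to $A_i$. After $O(t^{0.6})$ steps we can choose $N_i\subseteq X$. In the end, no vertex lies in more than $2m$ of the sets $N_i$.

To construct $B_j$, let $F=A_1\cup\dots\cup A_k\cup B_1\cup\dots\cup B_{j-1}$ and $U=U(F)$. Then $\sum_i|N_i\setminus U|\le6m|F|/\phi\le ks/4$. While $B_j$ misses at least $k/2$ of the sets $N_i$, some vertex of $U$ lies in at least $ks/(4n)\ge k/(4\sqrt t)$ of the missed sets. Add it to $B_j$, together with a shortest path in $G[U]$ that joins it to $B_j$. This ends after $O(\sqrt t)$ steps.

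Each $B_j$ is adjacent to at least $k/2$ of the sets $A_i$. So we have a minor with $2k$ vertices and at least $k^2/2$ edges. It has a subgraph of minimum degree at least $k/4=3\ell$, a contradiction.
\end{proof}

For $A\subseteq Y$ put $\iota(A)=c_Y(Y\setminus A)$, and let $\psi(t)=\min\{40t^{-1/10},1/(2K)\}$. Choose a minimal non-empty $A$ with $\iota(A)\le\psi(|A|/\ell)|A|$. Such a set exists, as $\iota(Y)=0$.

Suppose that $t=|A|/\ell>C$, and take $X$ from Claim~\ref{sparsecut}. Put $A'=X\cup\{z\in A:d(z,X)\ge D\}$ and $A''=A\setminus X$. Each vertex of $A'\cap A''$ contributes at most $1$ to each of $\iota(A')$ and $\iota(A'')$. Each edge between $X$ and $A\setminus A'$ adds at most $1/D$ to each. Hence
\[
\iota(A')+\iota(A'')\le\iota(A)+2c_A(X)<\psi(t)|A|+2\phi|X|.
\]
But $|A'|\le0.6|A|$, so by minimality the left side exceeds $\psi(0.6t)|X|+\psi(t)|A''|$. This is impossible, because $\psi(0.6t)-\psi(t)\ge2\phi$ when $C$ is large.

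Thus $|A|\le C\ell$. The set $(Y\setminus A)^*\subseteq A$ has at least $|A|-\iota(A)\ge|A|/2$ vertices, and its boundary is at most $\iota(A)\le|A|/(2K)$, as required.
\end{proof}

\section{Large frames contain small balanced frames}\label{large}

In this section we cut a small frame out of a large one. Some of its vertices may have low degree, so Theorem~\ref{bounded} does not apply. Instead we find so many possible centers that the uniform distribution on them satisfies~\eqref{balance}.

\begin{theorem}\label{local}
There is a constant $K\ge4$, depending only on $\gamma$, with the following property. Let $(Y,T,f)$ be a frame with $|N(y)|\ge(3/2+2\gamma)\ell$ for all $y\in Y$, and with $\beta(X)\ge\ell$ for all big $X\subseteq Y$. Let $W_0\subseteq Y$ be big, with $c(W_0)\le|W_0|/K$. Suppose that $c(X)>D$ for all big $X\subseteq W_0$. Then there is a cohesive balanced frame with $O(|W_0|)$ vertices.
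\end{theorem}

\begin{proof}
Put $\alpha=\gamma^2/8$ and $\zeta=\alpha^2/2000$. Choose $\Lambda$ large in terms of these, and $K$ large in terms of $\Lambda$. Define the increasing function
\[
h(x)=\begin{cases}\Lambda^{-1}e^{\Lambda(x-3)},&x\le3,\\ \Lambda^{-1}+x-3,&x\ge3.\end{cases}
\]
Choose a big $W\subseteq W_0$ that maximizes $\tau=|W|/(\ell\,h(\beta(W)/\ell))$, and put $a=\beta(W)/\ell\ge1$. Thus
\begin{equation}\label{opt}
|X|\le\tau\ell\,h(\beta(X)/\ell)\quad\text{for all big }X\subseteq W,\text{ with equality for }X=W.
\end{equation}
We have $\beta(W_0)\le\ell+c(W_0)\le2c(W_0)/\gamma$, and $h(x)\le x$ for $x\ge1$. So $\tau\ge\gamma K/2$. Also $|W|/a\ge\tau\ell\,h(1)/4$. By the choice of $K$, both $\tau$ and $|W|/(a\ell)$ are therefore as large as we need in terms of $\Lambda$. Since $h'\ge e^{-3\Lambda}$ on $[0,\infty)$, it follows from~\eqref{opt} that
\begin{equation}\label{slope}
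\beta(W)-\beta(X)\le\frac\gamma4\,|W\setminus X|\quad\text{for all big }X\subseteq W.
\end{equation}

Let $Y_1=\overline W$, $T_1=\{z\in T:d(z,W)\ge D\}$ and $L=(Y\cup T)\setminus(Y_1\cup T_1)$. These satisfy $|Y_1\cup T_1|\le|W|+a\ell/\theta=O(|W_0|)$. For $w\in W$ we have $\beta(W-w)\le\beta(W)+\theta-\theta d(w,L)/D$, so~\eqref{slope} gives $d(w,L)\le2D$. Hence
\begin{equation}\label{degree}
d(w,Y_1\cup T_1)\ge3\ell/2\quad\text{and}\quad d(w,Y_1)\ge0.49\ell\qquad(w\in W).
\end{equation}
By Lemma~\ref{flow} there is a $\theta$-flow to $Y_1\cup T_1$. Let $f_1(x)$ be the weight of its paths ending at $x$. Appending the flow to the fractional linkage shows that $(Y_1,T_1,f_1)$ is a frame. We write $\beta_1$ and $c_1$ for its boundary functions. From now on $\overline X$, $X^*$ and $N(v)$ also refer to this frame.

Put $g(w)=f(w)+\theta d(w,L)/D$ for $w\in W$, and $g=\theta$ on $Y_1\setminus W$. Then $u=g-f_1$ is non-negative on $Y_1$, and
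\[
\beta(W)=g(Y_1)+\theta|T_1|=\ell+u(Y_1).
\]
Let $X\subseteq Y_1$. Sort the neighbors of $X\cap W$ into those in $L$, those in $X\setminus W$, and the others. This gives
\begin{align}
\beta(X\cap W)&\le\beta_1(X)+u(X),\label{ineqA}\\
\theta c(X\cap W)&\le g(X)+\theta c_1(X).\label{ineqB}
\end{align}
As $\beta_1(X)\le f_1(X)+\theta|T_1|+\theta c_1(X)$, we obtain from~\eqref{ineqA} that
\begin{equation}\label{ineqC}
\beta(W)-\beta(X\cap W)\ge g(Y_1\setminus X)-\theta c_1(X).
\end{equation}
Together with~\eqref{slope}, and since $g=\theta$ on $Y_1\setminus W$, this shows that
\begin{equation}\label{ineqD}
|Y_1\setminus X|\le(1+\gamma)|W\setminus X|+c_1(X)\quad\text{if }X\cap W\text{ is big}.
\end{equation}
The rest of the proof consists of four claims.

\begin{claim}\label{shrink}
If $X\subseteq Y_1$ satisfies $\beta_1(X)\le1.1\ell$ and $\beta(X\cap W)\le\beta(W)-\alpha\ell$, then $|X\cap W|\le\zeta|W|/a$.
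\end{claim}

\begin{proof}
Put $W_1=X\cap W$, $W_2=X^*\cap W$ and $a_i=\beta(W_i)/\ell$. We may assume that $W_1$ is big. We have $\beta_1(X^*)\le\ell+\theta c_1(X)\le2.1\ell$. So~\eqref{ineqA}, applied to $X$ and to $X^*$, gives $a_1+a_2\le a+2.2$.

Suppose that $a_1\ge3$. By~\eqref{opt},
\[
\tau\ell(a-a_1)\le|W\setminus W_1|\le|W_2|+c_1(X)\le\tau\ell\,h(a_2)+2\ell .
\]
Here $h(a_2)\le\Lambda^{-1}+\max\{0,a-a_1-0.8\}$ and $a-a_1\ge\alpha$. So $\alpha\le\Lambda^{-1}+2/\tau$, which is false.

Thus $a_1<3$. If $a\le3+\alpha/2$, then $h(a_1)\le e^{-\Lambda\alpha/2}h(a)$. Otherwise $h(a_1)\le\Lambda^{-1}$ and $h(a)/a\ge\alpha/8$. In both cases $h(a_1)\le\zeta h(a)/a$, and~\eqref{opt} gives the claim.
\end{proof}

\begin{claim}\label{connected}
If $X\subseteq Y_1$ and $c_1(X)<D/4$, then $|X|<\ell/5$ or $|Y_1\setminus X|<\ell/5$. Moreover, $(Y_1,T_1,f_1)$ is cohesive.
\end{claim}

\begin{proof}
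Define $W_1,W_2$ as before, so that $|W|\le|W_1|+|W_2|+D/4$. Suppose that both are big. By~\eqref{ineqC} for $X$ and~\eqref{ineqB} for $X^*$,
\[
\beta(W)-\beta(W_1)\ge\theta\big(c(W_2)-2c_1(X)\big)\ge\theta D/2\ge\alpha\ell .
\]
The same holds with $W_1$ and $W_2$ interchanged. By Claim~\ref{shrink}, each of them has at most $\zeta|W|$ vertices, which is impossible. So exactly one of them is big. Applying~\eqref{ineqD} to $X$ or to $X^*$ gives the first assertion.

Every vertex of the frame has at least $D$ neighbors in $Y_1$. Suppose that $Y_1$ splits into two sets of size at least $D/2$ with fewer than $D^2/8$ edges between them. By the first assertion, one of them, say $A$, has fewer than $\ell/5$ vertices. If $|A\cap W|\ge D/4$, then~\eqref{degree} gives at least $D\ell/16$ edges between the two sets. Otherwise at least $D/4$ vertices of $A\setminus W$ have at least $3D/4$ neighbors each in $W\setminus A$. Both cases are contradictory.
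\end{proof}

Call $v\in W$ \emph{blocked} if the new frame has no $(1-\gamma/2)$-flow to $N(v)$. Put $M=2\zeta|W|/a$.

\begin{claim}\label{witness}
For each blocked $v$ there is a set $X_v\subseteq Y_1$ with $d(v,X_v)\ge0.49\ell$, $\beta_1(X_v)\le(1-\alpha)\ell$ and $|\overline{X_v}|\le M$.
\end{claim}

\begin{proof}
Take $X$ from Lemma~\ref{flow}. Then $d(v,X)\ge0.49\ell$ by~\eqref{degree}, and by~\eqref{ineqA},
\begin{equation}\label{gap}
\beta(W)-\beta(X\cap W)\ge\ell-\beta_1(X)>\frac\gamma2\,c_1(X).
\end{equation}
Suppose that $c_1(X)<D/4$. Then $|Y_1\setminus X|<\ell/5$ by Claim~\ref{connected}. By~\eqref{degree}, every vertex of $W\setminus X$ has at least $D$ neighbors in $X$. Thus $c_1(X)\ge|W\setminus X|$, and~\eqref{gap} contradicts~\eqref{slope}.

So $c_1(X)\ge D/4$, and the right side of~\eqref{gap} is at least $\alpha\ell$. By Claim~\ref{shrink}, $|X\cap W|\le M/2$. As $c_1(X)\le2\ell$, applying~\eqref{ineqD} to $X^*$ gives $|\overline X|\le(1+\gamma)(M/2+2\ell)+2\ell\le M$.
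\end{proof}

\begin{claim}\label{few}
At most $|W|/2$ vertices are blocked.
\end{claim}

\begin{proof}
Among the sets $X_v$, choose a maximal sequence $X_1,\dots,X_q$ such that each $Q_i=X_i\setminus\bigcup_{j<i}X_j$ has at least $0.45\ell$ vertices. Let $Q=\bigcup Q_i$. By maximality, each blocked vertex has at least $0.04\ell\ge D$ neighbors in $Q$. So the number of blocked vertices is at most
\[
|\overline Q|\le|Q|+\sum_ic_1(X_i)\le|Q|+q\ell/\theta\le4|Q|.
\]

Form a random set $I$ by including each $i$ independently with probability $p_i=\alpha|Q_i|/(4M)$. For $i\in I$ define $P_i$ as in Lemma~\ref{private}; these sets are disjoint. Call $i\in I$ \emph{spoiled} if $|Q_i\setminus P_i|\ge|Q_i|/2$. By Markov's inequality, the number $s$ of spoiled indices satisfies
\[
\mathbb E\,s\le\sum_i\frac{2p_i}{|Q_i|}\sum_jp_j|Q_i\cap\overline{X_j}|\le\frac\alpha2\sum_jp_j=\frac\alpha2\,\mathbb E|I|.
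\]
If $i\in I$ is not spoiled, then $P_i\cap W$ is big or $|P_i\setminus W|\ge\ell/8$. The latter occurs for at most $9a$ indices, since $|Y_1\setminus W|\le a\ell/\theta$. In the former case~\eqref{ineqA} gives $\beta_1(P_i)+u(P_i)\ge\ell$. The terms of $\beta_1$ other than $\theta c_1$ are monotone, so Lemma~\ref{private} yields
\[
(|I|-s-9a)\ell\le\sum_{i\in I}\beta_1(X_i)+u(Y_1)\le(1-\alpha)\ell|I|+a\ell .
\]
Taking expectations gives $\mathbb E|I|\le20a/\alpha$. But $\mathbb E|I|=\alpha|Q|/(4M)$. Hence $4|Q|\le320aM/\alpha^2=640\zeta|W|/\alpha^2\le|W|/2$.
\end{proof}

Let $\mu$ be uniform on the vertices of $W$ that are not blocked. There are at least $|W|/2\ge2\ell/\gamma$ of them. So the left side of~\eqref{balance} is at most $1-\gamma/2+\gamma/4$, and $(Y_1,T_1,f_1)$ is balanced.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\varepsilon\le1/100$. Put $\gamma=\varepsilon/10$. Take $K$ from Theorem~\ref{local}, and then $C$ from Theorem~\ref{amenable}. We first show that degree $(3/2+\varepsilon)\ell$ suffices when $\ell$ is at least some $\ell_0=\ell_0(\varepsilon)$. Suppose that $(G,S)$ is not knitted.

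The pair $(V(G)\setminus S,S)$ is a $(3/2+10\gamma)\ell$-region. Let $(Y,T,f)$ be the frame given by Theorem~\ref{frame}, with $D=\gamma\ell$. By Lemma~\ref{restrict} and Theorem~\ref{bounded}, every big $X\subseteq Y$ with $|X|\le C\ell$ has $c(X)>D$. By Lemma~\ref{minor}, $G[Y]$ has no dense minor. So Theorem~\ref{amenable} gives a non-empty $W_0\subseteq Y$ with $|W_0|\le C\ell$ and $c(W_0)\le|W_0|/K$.

The set $W_0$ is big. Otherwise each of its vertices would have at least $\ell/3$ neighbors in $Y\setminus W_0$, and then $c(W_0)\ge e(W_0,Y\setminus W_0)/\ell\ge|W_0|/3$. Theorem~\ref{local} now gives a cohesive balanced frame with $O(\ell)$ vertices. By Theorem~\ref{round}, $(G,S)$ is knitted, a contradiction.

For arbitrary $\ell$, put $c_\varepsilon=\ell_0$. Add $\ell_0$ new vertices, adjacent to all others, to both $G$ and $S$. Every separation of the new pair has order at least $\ell+\ell_0$, and the degrees outside $S$ are at least $(3/2+\varepsilon)(\ell+\ell_0)$. So the new pair is knitted. Taking the new vertices as singleton parts shows that $(G,S)$ is knitted.
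\end{proof}

\end{document}
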